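# Dyson Brownian motion with infinitely many particles: well-posedness and collisions for every β > 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\beta>0$, the infinite Dyson equation has a solution from a configuration $(x_j)$ if and only if $\sum_j(1+x_j^2)^{-1}<\infty$. Up to a common translation of all particles, the solution is strong and pathwise unique, with no regularity condition. Dyson Brownian motion extends continuously to the whole Laguerre–Pólya class. We deduce strong well-posedness of the bulk and soft-edge equations for all $\beta>0$, and show that the Airy$_\beta$ line ensemble is the stationary solution of the latter. At most one pair of particles collides at any positive time. Collisions occur only for $\beta<1$, at a set of times of Hausdorff dimension $(1-\beta)/2$. The main tool is a weighted $\ell^1$ stability estimate that is uniform in the number of particles and insensitive to collisions.

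## 1. Introduction

Fix $\beta>0$ and put $k=\beta/2$. Dyson Brownian motion is the ordered system
$$dX_j=dB_j+k\sum_{l\ne j}\frac{dt}{X_j-X_l},\tag{1}$$
where the $B_j$ are independent standard Brownian motions.

For finitely many particles, (1) is well posed and collisions occur exactly when $\beta<1$ [CL1]. They are simple [CL2], and their times have dimension $(1-\beta)/2$ [HA]. Andraus, Hufnagel and Małecki [AHM] proved simplicity of collisions, and bounds on this dimension, for variable coefficients.

The scaling limits of random matrix theory have infinitely many particles. The sum in (1) then diverges, and constructing the dynamics is itself a problem.

### Previous results

* **Equilibrium, $\beta=1,2,4$.** Osada and Tanemura solved the bulk and edge equations for almost every equilibrium configuration [O, OT1, OT2].
* **Bulk, $\beta\ge1$.** Tsai [T] proved strong well-posedness when $x_j=j/\rho+O(|j|^{1-\alpha})$ and the gaps satisfy an averaged $\ell^p$ bound. Uniqueness holds among solutions that keep these properties. He predicted collisions for $\beta<1$. Assiotis and Suzuki [AS] proved that the $\mathrm{Sine}_\beta$ Dirichlet-form diffusion can collide exactly when $\beta<1$. They list the construction of strong solutions for $\beta<1$ as open.
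* **Soft edge.** The stationary limit, the Airy$_\beta$ line ensemble, exists for all $\beta$ [La, GXZ, HZ]. Labelled weak solutions associated with the Airy$_\beta$ process are constructed in [LD]. Huang and Zhang [HZ] point out that well-posedness from a fixed initial condition is missing outside $\beta=1,2,4$.
* **General initial data, $\beta=2$.** Extending [KT], Assiotis and Li [AL] associate a determinantal process with every Laguerre–Pólya function. They prove convergence of finite-dimensional distributions, and obtain path convergence and the Markov property under extra hypotheses. They leave open the labelled equations for dense configurations and for a nonzero Gaussian factor. Their results for other $\beta\ge1$ stay within Tsai's class.

We treat all $\beta>0$ and all admissible initial data at once.

### The existence criterion

Write
$$\langle u\rangle=(1+u^2)^{1/2},\qquad w(u)=\frac1{1+u^2},\qquad h(u)=\frac u{1+u^2}.$$
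A *configuration* is a nondecreasing sequence $x\in[-\infty,\infty]^{\mathbb Z}$ with $x_j\to\pm\infty$ as $j\to\pm\infty$. Its finite entries are the *particles*, and they may coincide. Infinite entries are placeholders: they never move and contribute nothing to interaction sums. Put
$$Q(x)=\sum_jw(x_j).$$
A *configuration process* is an adapted configuration-valued process whose particles have continuous real paths. By monotonicity and compactness, $X_j\to\pm\infty$ uniformly on compact time intervals. Filtrations satisfy the usual conditions.

Consider (1) with an arbitrary drift common to all particles:
$$dX_j=dB_j+k\Big\{\sum_l\Big[\frac{\mathbf 1_{l\ne j}}{X_j-X_l}+h(X_l)\Big]-a(t)\Big\}dt.\tag{D}$$
The terms $h(X_l)$ and $a$ cancel from the equations for the gaps. The summation rules in (B), (E) and (E′) below are particular choices of $a$.

A *solution* of (D) is a configuration process $X$, together with some progressively measurable real $a$, for which the equation makes sense and holds. That is, for almost every $t$ the particles are distinct and the series converge (equivalently, $Q(X(t))<\infty$), and each drift is locally integrable in time.

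**Theorem 1.** *Let $\beta>0$ and let $x$ be a configuration.*

*(a) Equation (D) has a solution from $x$ on some interval $[0,T)$, $T>0$, if and only if $Q(x)<\infty$. In that case it has a strong solution on $[0,\infty)$.*

*(b) For any two solutions $X,\tilde X$ from $x$ with the same Brownian motions, $X_j(t)-\tilde X_j(t)$ does not depend on $j$.*

### The canonical dynamics

A *state* is a pair $(x,\zeta)$ with $\zeta=a+iq\in\mathbb C$ and $c:=q-Q(x)\ge0$. States converge if $\zeta$ and every $x_j\in[-\infty,\infty]$ converge. The Stieltjes transform of a state is
$$m(z)=a+cz+\sum_j\Big[\frac1{x_j-z}-h(x_j)\Big]=a+qz+(1+z^2)\sum_j\frac{w(x_j)}{x_j-z}.\tag{2}$$
Thus $m(i)=\zeta$. These are exactly the functions $-P'/P$ with $P$ in the Laguerre–Pólya class, the nonzero locally uniform limits of real-rooted polynomials. The force on particle $j$ is
$$b_j(x,\zeta)=-\lim_{z\to x_j}\Big[m(z)-\frac1{x_j-z}\Big]=\sum_l\Big[\frac{\mathbf 1_{l\ne j}}{x_j-x_l}+h(x_l)\Big]-a-cx_j.\tag{3}$$

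As in [AHM], we allow a position-dependent temperature. Let $\sigma\in C^1(\mathbb R)$ satisfy $0<\inf\sigma\le\sup\sigma<\infty$ and $|\sigma'(u)|\le C/\langle u\rangle$. Dyson's model is $\sigma\equiv1$. The *canonical system* is
$$dX_j=\sigma(X_j)\,dB_j+k\,b_j(X,\zeta)\,dt,\tag{P}$$
$$d\zeta=\Big[k\zeta\, m_t'(i)+\sum_j\frac{\sigma^2(X_j)-k}{(X_j-i)^3}\Big]dt-\sum_j\frac{\sigma(X_j)}{(X_j-i)^2}\,dB_j.\tag{Z}$$
Here $X$ is a configuration process whose reciprocal gaps are locally integrable in time, $\zeta$ is continuous and adapted, and $(X(t),\zeta(t))$ is a state with transform $m_t$.

**Theorem 2.** *Let $\beta>0$, let $(x,\zeta)$ be any state, and put $T_*=1/(kc)\in(0,\infty]$.*

*(a) The canonical system has a pathwise unique strong solution on $[0,T_*)$. It satisfies $c(t)=c/(1-kct)$, so $T_*$ is its exact lifetime.*

*(b) If initial states converge to $(x,\zeta)$, the solutions driven by the same Brownian motions converge in probability, coordinatewise and locally uniformly on $[0,T_*)$. The solutions form a strong Markov family.*

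*(c) If $x$ is finite and $m(z)=v+\sum_j(x_j-z)^{-1}$, then (P) is the finite system (1), with noise $\sigma(X_j)dB_j$ and additional drift $-kv$.*

Suppose the Stieltjes transforms of a sequence of finite configurations converge in the upper half-plane. Then the counting measures converge vaguely, so the states converge after relabelling. Theorem 2 shows that the Dyson Brownian motions converge on path space. Every state arises in this way.

### Bulk and soft edge

Let $\mathcal X_\rho$, for $\rho>0$, be the set of configurations such that $x_j/j\to1/\rho$ as $j\to\pm\infty$ and $\lim_n\sum_{|j|\le n}h(x_j)$ exists. Tsai's bulk equation is
$$dX_j=dB_j+k\lim_{n\to\infty}\sum_{0<|l-j|\le n}\frac{dt}{X_j-X_l}.\tag{B}$$

Let $\mathcal X_{\rm Ai}$ be the set of configurations belonging to a state with $m(iy)-\sqrt{iy}\to0$ as $y\to\infty$. Call $x$ *Airy-bounded* if its particles are $x_{-1}\ge x_{-2}\ge\cdots$ and $\sup_j|x_{-j}-\mathfrak a_j|<\infty$, where the $\mathfrak a_j$ are the zeros of the Airy function. Such configurations lie in $\mathcal X_{\rm Ai}$. The edge equation, with a smooth cutoff and with the sharp cutoff of [OT2], reads
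$$dX_j=dB_j+k\lim_{y\to\infty}\Big\{\sum_l\Big[\frac{\mathbf 1_{l\ne j}}{X_j-X_l}+\frac{X_l}{X_l^2+y^2}\Big]-\sqrt{y/2}\Big\}dt,\tag{E}$$
$$dX_j=dB_j+k\lim_{y\to\infty}\Big\{\sum_{l\ne j,\ |X_l|<y}\frac1{X_j-X_l}-\frac{2\sqrt y}\pi\Big\}dt.\tag{E$'$}$$

**Theorem 3.** *Let $\beta>0$. In (a) and (b), uniqueness is pathwise, among all configuration processes that solve the equation with locally integrable drifts.*

*(a) From every $x\in\mathcal X_\rho$, (B) has a unique strong solution. It stays in $\mathcal X_\rho$.*

*(b) From every $x\in\mathcal X_{\rm Ai}$, (E) has a unique strong solution. It stays in $\mathcal X_{\rm Ai}$. If $x$ is Airy-bounded, it is also the unique solution of (E′).*

*(c) Started from $\mathrm{Sine}_\beta$, the unlabelled solution of (B) is stationary and reversible. Started from the Airy$_\beta$ point process, the solution of (E) has the law of $t\mapsto\mathcal A^\beta(kt)$, where $\mathcal A^\beta$ is the Airy$_\beta$ line ensemble normalised as in [HZ]. In particular, $\mathcal A^\beta$ is Markov.*

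### Collisions

**Theorem 4.** *Let $X$ be a canonical solution. For neighbouring particles put $\mathcal Z_j=\{t\in(0,T_*):X_j(t)=X_{j+1}(t)\}$. The following hold almost surely.*

*(a) The sets $\mathcal Z_j$ are pairwise disjoint.*

*(b) For every $j$ and every open interval $J$, with $\sup\varnothing=0$,*
$$\dim_H(\mathcal Z_j\cap J)=\sup_{t\in\mathcal Z_j\cap J}\Big(\frac12-\frac k{\sigma^2(X_j(t))}\Big)_+.$$

*(c) Let $\sigma\equiv1$. If $\beta\ge1$, all $\mathcal Z_j$ are empty. If $\beta<1$ and $c=0$, every $\mathcal Z_j$ is unbounded. If $\beta<1$ and infinitely many initial gaps are bounded by one constant, then $\bigcup_j\mathcal Z_j$ has dimension $(1-\beta)/2$ in every open subinterval of $(0,T_*)$.*

By Theorem 1(b), this applies to every solution of (D), including the bulk dynamics and the Airy$_\beta$ line ensemble. It confirms Tsai's prediction. For the finite systems covered here, part (b) replaces the two bounds of [AHM] by an equality.

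### Method

The new ingredient is Lemma 5. For the weights $\langle u\rangle^{-p}$ with $3\le p\le4$, it controls the collision singularity and the long-range interaction at the same time.

Several ideas are borrowed:

* Extended states come from [AM, AL], and the use of Nevanlinna functions from [HZ].
* Contraction between coupled finite systems appears in [GM, BEYY].
* Characteristics are used as in [HL], and boundary terms are removed as in [CL1].
* The local Bessel comparisons follow [CL2, AHM].

## 2. The stability estimate

Put
$$K(u,v)=\frac1{u-v}+(u+v)w(v)=\frac{w(v)}{w(u)(u-v)}.$$
Then (3) becomes
$$b_j=\sum_{l\ne j}K(x_j,x_l)+2h(x_j)-a-qx_j.\tag{4}$$

For $p\in[3,4]$ let $\phi(u)=\langle u\rangle^{-p}$. For $u,\tilde u\in[-\infty,\infty]$ let $D(u,\tilde u)=|\int_u^{\tilde u}\phi|$, and let $w^*(u,\tilde u)$ be the maximum of $w$ between $u$ and $\tilde u$. Define
$$d_p(x,\tilde x)=\sum_{j\in\mathbb Z}D(x_j,\tilde x_j).$$
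We need four elementary facts.

1. Since $D(u,\pm\infty)\le C\langle u\rangle^{1-p}$ for $\pm u\ge0$, we have $d_p(x,\tilde x)\le C(Q(x)+Q(\tilde x)+n)$. Here $n$ is the number of $j$ for which $x_j$ and $\tilde x_j$ have opposite signs.
2. For $p>3$, convergence of states is equivalent to convergence in $d_p+|\zeta-\tilde\zeta|$. Indeed, the tails beyond $\pm R$ contribute at most $CR^{3-p}(q+\tilde q)$.
3. By (2), $|m(z)-\tilde m(z)|\le C(d_4+|\zeta-\tilde\zeta|)$, locally uniformly in $\operatorname{Im}z>0$.
4. We have
$$\sum_jw^*(x_j,\tilde x_j)\le Q(x)+Q(\tilde x)+Cd_p(x,\tilde x).\tag{5}$$
For entries of the same sign, the maximum is at an endpoint. For opposite signs, use $1-w(u)\le CD(0,u)$.

**Lemma 5.** *Let $p\in[3,4]$. Let $0\le\psi\in C_c^2(\mathbb R)$ satisfy $|\psi^{(r)}(u)|\le A\langle u\rangle^{2-p-r}$ for $r=0,1,2$. Put*
$$F(u,v)=\frac{\psi(u)w(v)}{u-v},$$
*with $F=0$ if an argument is infinite. Let $u<v$ and $\tilde u<\tilde v$, with equality allowed at $\pm\infty$. Let $s,s'\in\{\pm1\}$ be the signs of $u-\tilde u$ and $v-\tilde v$, chosen arbitrarily in case of equality. Then*
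$$s[F(u,v)-F(\tilde u,\tilde v)]+s'[F(v,u)-F(\tilde v,\tilde u)]\le CA\big[D(u,\tilde u)w^*(v,\tilde v)+D(v,\tilde v)w^*(u,\tilde u)\big],$$
*where $C$ is an absolute constant.*

*Proof.* Take $A=1$. We first show that for all real $u\ne v$,
$$\partial_uF(u,v)+|\partial_uF(v,u)|\le C\phi(u)w(v).\tag{6}$$
The two derivatives are
$$\partial_uF(u,v)=-w(v)\frac{\psi(u)+\psi'(u)(v-u)}{(u-v)^2},\qquad \partial_uF(v,u)=\psi(v)\frac{w(u)+w'(u)(v-u)}{(u-v)^2}.$$
Write $U=\langle u\rangle$ and $V=\langle v\rangle$.

Suppose $|u-v|\le U/2$. Since $|w'(u)|\le2w(u)/U$, the second derivative is nonnegative. The left side of (6) therefore equals
$$\frac{w(v)R_\psi-\psi(v)R_w}{(u-v)^2},\qquad R_f:=f(v)-f(u)-f'(u)(v-u).$$
Between $u$ and $v$ we have $U/2\le\langle\cdot\rangle\le3U/2$. Taylor's theorem bounds the expression by $CU^{-p-2}$, which gives (6).

Suppose $|u-v|>U/2$. Then $|u-v|\ge M/3$, where $M=\max(U,V)$. Hence $|\partial_uF(u,v)|\le CU^{-p}V^{-2}$, and
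$$|\partial_uF(v,u)|\le C\frac{V^{2-p}U^{-3}}M=CU^{-p}V^{-2}\,\frac{U^{p-3}V^{4-p}}M.$$
The last fraction is at most $1$ because $3\le p\le4$. This proves (6).

For finite arguments, join $(\tilde u,\tilde v)$ to $(u,v)$ by a segment $(u_\theta,v_\theta)$, $0\le\theta\le1$. It avoids the diagonal. By (6),
$$\frac d{d\theta}\big[sF(u_\theta,v_\theta)+s'F(v_\theta,u_\theta)\big]\le C|u-\tilde u|\phi(u_\theta)w(v_\theta)+C|v-\tilde v|\phi(v_\theta)w(u_\theta).$$
Integrating gives the claim. Infinite arguments follow by approximation with large finite values that preserve the order. ∎

**Proposition 6.** *Let $(X,\zeta)$ and $(\tilde X,\tilde\zeta)$ be state-valued solutions of (P) with the same Brownian motions and with locally integrable reciprocal gaps. The processes $\zeta,\tilde\zeta$ need only be progressively measurable. Put*
$$W=d_p(X,\tilde X),\qquad \Delta=W+|\zeta-\tilde\zeta|.$$
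*Let $\tau\le T$ be a stopping time such that $|\zeta|,|\tilde\zeta|,W\le R$ on $[0,\tau)$. Then*
$$\mathbb E\sup_{s\le t\wedge\tau}W(s)^2\le CW(0)^2+C\,\mathbb E\int_0^{t\wedge\tau}\Delta(s)^2ds.\tag{7}$$
*If both processes also solve (Z), then*
$$\mathbb E\sup_{s\le\tau}\Delta(s)^2\le C\big(\Delta(0)^2+e^{-2/(p-3)}\big),\tag{8}$$
*where the last term is $0$ for $p=3$. The constant depends only on $R,T,k,\sigma$.*

*Proof.* Let $\chi$ be a smooth, even, compactly supported cutoff, equal to $1$ near $0$ and nonincreasing on $[0,\infty)$. For $L\ge1$ put $\phi_L(u)=\chi(u/L)\phi(u)$ and $\Phi_L(u)=\int_0^u\phi_L$. Lemma 5 applies to $\psi=\phi_L/w$, uniformly in $L$ and $p$. By (4) and Itô's formula,
$$d\Phi_L(X_j)=(\sigma\phi_L)(X_j)\,dB_j+G(X_j,\zeta)\,dt+k\sum_{l\ne j}F(X_j,X_l)\,dt,$$
where $G(u,\zeta)=\frac12\sigma^2(u)\phi_L'(u)+k\phi_L(u)(2h(u)-a-qu)$.

Since $\sigma$ is Lipschitz, $X_j-\tilde X_j$ has no local time at $0$. Let $s_j=1$ if $X_j>\tilde X_j$, and $s_j=-1$ otherwise. Apply the Tanaka and Itô formulas to $\Phi_L(X_j\vee\tilde X_j)-\Phi_L(X_j\wedge\tilde X_j)$. This gives
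$$d|\Phi_L(X_j)-\Phi_L(\tilde X_j)|=s_j\,d\big(\Phi_L(X_j)-\Phi_L(\tilde X_j)\big).$$
The identity is trivial if one entry is a placeholder.

Let $W_L$ be the sum of these absolute values. On $[0,T]$ only finitely many $j$ contribute, and their interaction series converge absolutely. We may therefore group the interaction terms in pairs $j<l$. By Lemma 5 and (5), their total is at most $CW$ before $\tau$.

For the remaining terms, when $|\zeta|\le R$,
$$|\partial_uG|+|(\sigma\phi_L)'|\le C\phi,\qquad |G(u,\zeta)-G(u,\tilde\zeta)|\le k\,w(u)|\zeta-\tilde\zeta|.$$
Consequently, for $t\le\tau$,
$$W_L(t)\le W(0)+M_L(t)+C\int_0^t\Delta\,ds,$$
where $M_L$ is a martingale with $d\langle M_L\rangle\le CW^2dt$. Doob's inequality and $W_L\uparrow W$ give (7).

Now consider (Z). By (2), $m'(i)=q+2i\sum_jw(x_j)/(x_j-i)$. The functions $w(u)/(u-i)$ and $(\sigma^2(u)-k)(u-i)^{-3}$ vanish at infinity and have derivatives $O(\langle u\rangle^{-4})$. So the two drifts in (Z) differ by at most $C\Delta$.

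The noise coefficient $\gamma(u)=\sigma(u)(u-i)^{-2}$ satisfies $|\gamma'|\le C\langle u\rangle^{-3}$. Put $\varrho=e^{1/(p-3)}$. Where $\langle u\rangle\le\varrho$ we have $\langle u\rangle^{-3}\le e\,\phi(u)$. Integrating separately over this region and its complement gives
$$|\gamma(u)-\gamma(\tilde u)|\le CD(u,\tilde u)+C\min\{\varrho^{-2},w^*(u,\tilde u)\}.$$
By (5), $\sum_j|\gamma(X_j)-\gamma(\tilde X_j)|^2\le C(W^2+\varrho^{-2})$. Doob's inequality, (7) and Gronwall's lemma give (8). ∎

## 3. Finite systems

If $x$ is finite, then $m(z)=v+cz+\sum_j(x_j-z)^{-1}$ for some real $v$. For $t<1/(kc)$ put $v_t=v/(1-kct)$ and $c_t=c/(1-kct)$, and consider
$$dX_j=\sigma(X_j)\,dB_j+k\Big[\sum_{l\ne j}\frac1{X_j-X_l}-v_t-c_tX_j\Big]dt.\tag{9}$$
This equation has a unique ordered strong solution, with integrable reciprocal gaps, from any ordered initial point. Without the affine term, that is the theorem of Cépa and Lépingle [CL1, §3]. With it, weak existence follows by Girsanov's theorem, or from [Ma, Theorem 1]. There is no explosion, since the drift of $|X|^2$ is at most $C(1+|X|^2)$ on compact time intervals. Pathwise uniqueness holds because the interaction is minus the gradient of a convex function.

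Put $m_t(z)=v_t+c_tz+\sum_j(X_j-z)^{-1}$. Use Itô's formula and the symmetrisation
$$-\sum_{j\ne l}\frac1{(X_j-z)^2(X_j-X_l)}=\sum_{j\ne l}\frac1{(X_j-z)(X_l-z)^2}.$$
The result is
$$dm_t(z)=\Big[k\,m_t(z)m_t'(z)+\sum_j\frac{\sigma^2(X_j)-k}{(X_j-z)^3}\Big]dt-\sum_j\frac{\sigma(X_j)}{(X_j-z)^2}\,dB_j.\tag{10}$$
Thus $(X,m_t(i))$ solves the canonical system.

For every state and $\operatorname{Im}z>0$,
$$|m'(z)|\le c+\sum_j|x_j-z|^{-2}=\frac{\operatorname{Im}m(z)}{\operatorname{Im}z}.\tag{11}$$
Also, $m(z)/z\to c$ as $z\to\infty$ nontangentially.

**Lemma 7.** *Let $T>0$, $\delta\in(0,1)$ and $y\ge1$ satisfy $kT(|m_0(iy)|+1)<(1-\delta)y$. For the solution of (9) and $0<\varepsilon\le1$,*
$$\mathbb P\Big(\sup_{t\le T}\big|m_t\big(iy-kt\,m_0(iy)\big)-m_0(iy)\big|>\varepsilon\Big)\le\frac C{\varepsilon^2y^2},\tag{12}$$
*where $C$ depends only on $T,\delta,k,\sigma$.*

*Proof.* The hypothesis implies $kTc<1$. Solve $\dot z_t=-km_t(z_t)$ with $z_0=iy$, and put $\mu_t=m_t(z_t)$. Stop at time $T$ or when $|\mu_t-\mu_0|=1$.

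Until then, $z_t$ stays in the disc $\mathbb D=\{|z-iy|\le(1-\delta)y\}$, and $\operatorname{Im}\mu_t/\operatorname{Im}z_t\le C$. The term $km_tm_t'$ in (10) cancels in $d\mu_t$. By (11), $\mu$ has drift $O(1/y)$ and quadratic variation rate $O(1/y^2)$. So the stopped process satisfies $\mathbb E\sup_t|\mu_t-\mu_0|^2\le C/y^2$.

If this supremum is at most $\varepsilon'<1$, there is no early stopping, and $|z_t-(iy-kt\mu_0)|\le kT\varepsilon'$. Both points lie in $\mathbb D$, where $|m_t'|\le C$ by Harnack's inequality and (11). Take $\varepsilon'$ to be a small multiple of $\varepsilon$. ∎

## 4. Proof of Theorem 2

A *cluster* at time $t$ is a maximal set of labels of coinciding particles; it may be a singleton. A finite interval $I$ of labels is *isolated* on a time interval if its particles meet no other particle there. Every cluster at time $t$ is isolated near $t$.

For $j\in I$, formula (4) gives
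$$b_j=\sum_{l\in I\setminus\{j\}}\frac1{x_j-x_l}+e_I(x_j),\qquad e_I(u)=\sum_{l\in I}(u+x_l)w(x_l)+\sum_{l\notin I}K(u,x_l)-a-qu,\tag{13}$$
and
$$e_I'(u)=-c-\sum_{l\notin I}(u-x_l)^{-2}.\tag{14}$$

**Step 1: uniqueness.** For two canonical solutions, $|\zeta|$, $|\tilde\zeta|$ and $d_3(X,\tilde X)$ are pathwise bounded on compact time intervals. Apply (8) with $p=3$, stopping when one of them exceeds $R$, and let $R\to\infty$. Together with Section 3, this also proves (c).

**Step 2: convergence of truncations.** Fix $T<T_*$. Obtain $x^n$ from $x$ by replacing $x_j$ with $\pm\infty$ for $\pm j>n$. Then $(x^n,\zeta)$ is a state, $d_3(x^n,x)\to0$, and $c^n\downarrow c$. For large $n$, Section 3 gives solutions $(X^n,\zeta^n)$ on $[0,T]$.

Choose $\delta$ with $kTc<1-\delta$. The hypothesis of Lemma 7 holds when $y$ is large and then $n$ is large. With probability at least $1-C/y^2$, each $m^n_t$, $t\le T$, is therefore bounded by $|m_0^n(iy)|+1$ at some point of $\mathbb D$. Harnack's inequality and (11) then bound $|m^n_t(i)|$ by a constant depending on $y$ but not on $n$. Hence the variables $\sup_{t\le T}|\zeta^n(t)|$ are tight.

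Apply (8) with $p=3$ to two truncations, stopping when $\Delta$ reaches $1$ or one of the $|\zeta|$'s reaches $R$. It follows that $(X^n,\zeta^n)$ is Cauchy in probability for $d_3+|\zeta-\tilde\zeta|$, uniformly on $[0,T]$.

The limit $(X,\zeta)$ is a continuous state-valued process adapted to the Brownian motions. Its initial placeholders remain placeholders. Pass to an almost surely convergent subsequence.

**Step 3: no particle escapes.** We show, by upward induction on $j$, that each particle is bounded above on $[0,T]$. For all sufficiently negative $j$ we have $X_j<0$ on $[0,T]$, because $X$ is uniformly $d_3$-close to a truncation.

Suppose $\sup_tX_{j-1}<R$, with $R>0$. Then $X^n_{j-1}\le R$ for large $n$. Whenever $X^n_j\ge R+1$, formula (4) gives
$$b_j(X^n,\zeta^n)\le\frac{(1+(X^n_j)^2)\,q^n}{X^n_j-R}+1+|a^n|\le CX^n_j,$$
where $C$ is random but independent of $n$. Put $M^n_j=\int\sigma(X^n_j)dB_j$. Gronwall's lemma gives $\sup_tX^n_j\le C'(1+\sup_t|M^n_j|)$. The right side has finite lower limit by Doob's inequality and Fatou's lemma. So $X_j$ is bounded above.

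Lower bounds are symmetric. Thus $X$ is a configuration process. Along a further subsequence, $M^n_j\to M_j:=\int\sigma(X_j)dB_j$ uniformly, almost surely, for each $j$.

**Step 4: the limit solves the system.** Equation (Z) passes to the limit, since its coefficients are locally Lipschitz for $d_3+|\zeta-\tilde\zeta|$.

Let $I$ be isolated for $X$ on a compact time interval $J$. Then $e^n_I(X^n_j)\to e_I(X_j)$ uniformly on $J$ for $j\in I$; the tails are controlled by $K(u,v)=O(|v|^{-3})$. Sum the equations for $X^n_j$ over $j\in I$ with $j\le r$. The singular terms that remain all have the same sign, so
$$\limsup_n\int_J\frac{dt}{X^n_{r+1}-X^n_r}<\infty\qquad(r,r+1\in I).$$
By Fatou's lemma and compactness of $[0,T]$, the reciprocal gaps of $X$ are integrable. The same bound shows that the continuous adapted process
$$V_j(t)=X_j(t)-x_j-M_j(t)-k\int_0^tb_j(X,\zeta)\,ds$$
has finite variation. Summing over all of $I$ cancels the singular terms, so $\sum_{j\in I}V_j$ is constant on $J$.

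A gap $\Gamma=X_{r+1}-X_r$ is a nonnegative semimartingale with $\int d\langle\Gamma\rangle/\Gamma<\infty$. By the occupation formula and right-continuity of local times, its local time at $0$ vanishes. Tanaka's formula gives $\mathbf 1_{\Gamma=0}\,d\Gamma=0$. Since $\{\Gamma=0\}$ has zero Lebesgue measure, $dV_r=dV_{r+1}$ on that set.

Hence, on the set of times at which $I$ is a cluster, the measures $dV_j$, $j\in I$, are equal and sum to zero. There are countably many $I$, so $V_j\equiv0$. This proves (P). By uniqueness, the solutions for different $T<T_*$ agree.

**Step 5: the lifetime.** Estimate (12) passes to the limit. Apply it with integer $y=n$ and $\varepsilon=n^{-1/4}$. By Borel–Cantelli, almost surely, for all $t<T_*$,
$$m_t(z_n)-m_0(in)\to0,\qquad z_n:=in-kt\,m_0(in).\tag{15}$$
Since $m_0(in)=icn+o(n)$, this gives $c(t)(1-kct)=c$. If $T_*<\infty$, then $q(t)\ge c(t)\to\infty$ as $t\uparrow T_*$.

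**Step 6: continuity.** Let $(x^n,\zeta^n)\to(x,\zeta)$ be any convergent sequence of states. Fatou's lemma gives $\limsup c^n\le c$. So for $T<T_*$ and large $n$, the solutions exist on $[0,T]$.

Take $p\in(3,4]$, and stop when $|\zeta|\ge R-1$ or $\Delta\ge1$. Since $d_4\le d_p$, estimate (8) gives, for $\varepsilon<1$,
$$\limsup_n\mathbb P\Big(\sup_{t\le T}\big[d_4(X^n,X)+|\zeta^n-\zeta|\big]>\varepsilon\Big)\le\mathbb P\Big(\sup_{t\le T}|\zeta|\ge R-1\Big)+\frac{C_R\,e^{-2/(p-3)}}{\varepsilon^2}.$$
Let $p\downarrow3$ and then $R\to\infty$.

In particular, the law of the solution is measurable in the initial state. The strong Markov property follows from uniqueness, applied to the equation restarted at a stopping time. ∎

## 5. Proof of Theorem 1

Take $\sigma\equiv1$. If $Q(x)<\infty$, let $(X^0,\zeta^0)$ be the canonical solution from $(x,iQ(x))$. It is global and has $c(t)\equiv0$. By (3), it solves (D) with $a^0=\operatorname{Re}\zeta^0$.

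Now let $(X,a)$ be any solution of (D) on $[0,T)$. Write $Q(t)=Q(X(t))$ and $K_0(u,v)=(u-v)^{-1}+h(v)$.

**Step 1: $Q$, $a$ and the reciprocal gaps are locally integrable.** Fix $t_0<T$. If there are finitely many particles, $Q$ is bounded. Otherwise choose two clusters $I<I'$ at time $t_0$. Near $t_0$, for $j\in I$, $j'\in I'$ and all $l$ outside a finite set,
$$K_0(X_j,X_l)-K_0(X_{j'},X_l)=\frac{X_{j'}-X_j}{(X_l-X_j)(X_l-X_{j'})}\ge C^{-1}w(X_l),$$
and $|K_0(X_j,X_l)|\le Cw(X_l)$.

In the average drift of a cluster, the internal singular terms cancel. Subtracting the averages for $I$ and $I'$ shows that $Q$ is integrable near $t_0$. In both cases, the average drift of one cluster then shows that $a$ is integrable near $t_0$. Finally, summing the drifts over the labels $j\le r$ of a cluster shows that $1/(X_{r+1}-X_r)$ is integrable near $t_0$.

**Step 2: $Q$ is locally bounded, including at time $0$.** Fix $T'<T$ and put $Q_n=\sum_{|j|\le n}w(X_j)$. For all large $n$, depending on the path, $X_{n+1}>1$ and $X_{-n-1}<-1$ on $[0,T']$.

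The outer field $H(u)=\sum_{|l|>n}K_0(u,X_l)$ is nonincreasing on $(X_{-n-1},X_{n+1})$. Since $K_0(0,v)=-w(v)/v$, we have $|H(0)|\le Q$. Also, $w'(u)$ has the sign of $-u$, and $|w'|\le w$. Therefore
$$w'(X_j)H(X_j)\ge w'(X_j)H(0)\ge-Q\,w(X_j)\qquad(|j|\le n).$$
For inner pairs we use the identity
$$w'(u)K_0(u,v)+w'(v)K_0(v,u)=w(v)\operatorname{Re}\frac1{(u-i)^2}+w(u)\operatorname{Re}\frac1{(v-i)^2}.$$
Its right side has modulus at most $2w(u)w(v)$. Since $|w''|\le Cw$, Itô's formula gives
$$d\log Q_n\ge dN_n-C(1+Q+|a|)\,dt,$$
where $N_n=\int Q_n^{-1}\sum_{|j|\le n}w'(X_j)\,dB_j$ satisfies $\langle N_n\rangle_t\le t$. Hence, for $s\le t\le T'$,
$$Q_n(s)\le Q(t)\exp\Big(C\int_0^{T'}(1+Q+|a|)\,dr+2\sup_{r\le T'}|N_n(r)|\Big).$$
By Doob's inequality and Fatou's lemma, $\liminf_n\sup|N_n|<\infty$ almost surely. Moreover, $Q_n\uparrow Q$, and $Q(t)<\infty$ for almost every $t$. So $Q$ is bounded on compact subsets of $[0,T)$. In particular $Q(x)<\infty$, which proves (a).

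**Step 3: uniqueness.** Solve the pathwise equation
$$\dot f=k\Big[a-a^0+\sum_l\big(h(X_l+f)-h(X_l)\big)\Big],\qquad f(0)=0.$$
By Step 2 and $|h'|\le w$, the right side is locally Lipschitz in $f$. By Step 1, it is locally integrable in time. So there is a unique maximal solution, and it is adapted.

The process $Y_j=X_j+f$ solves (P) with $\zeta=a^0+iQ(Y)$, and
$$|\zeta-\zeta^0|=|Q(Y)-Q(X^0)|\le2d_3(Y,X^0).$$
Stop when $|f|$, $|\zeta|$, $|\zeta^0|$ or $d_3(Y,X^0)$ exceeds $R$. Estimate (7) with $p=3$ and Gronwall's lemma give $Y=X^0$ up to that time.

Letting $R\to\infty$, we get $f=X^0_j-X_j$ for every particle $j$, as long as $f$ exists. This identity also prevents $f$ from exploding before $T$. Thus every solution is a common translate of $X^0$. ∎

## 6. Proof of Theorem 3

Take $\sigma\equiv1$. Let $g(z)=i\pi\rho$ in the bulk and $g(z)=\sqrt z$ at the edge. Call a state *normalised* if $m(iy)-g(iy)\to0$ as $y\to\infty$. Then $c=0$, and $a$ is determined by $x$.

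**Step 1: the drifts.** Put $\nu_y=y^{-1}\sum_l\delta_{x_l/y}$ and $f_0(u)=h(u)-\mathbf 1_{|u|\ge1}/u$. The function $f_0$ is odd, bounded and $O(|u|^{-3})$. For any state with $c=0$,
$$\operatorname{Im}m(iy)=\int w\,d\nu_y,\qquad \operatorname{Re}m(iy)=a-\sum_{|x_l|<y}h(x_l)+\int f_0\,d\nu_y+o(1).\tag{16}$$

*Bulk.* Suppose $x_j/j\to1/\rho$. Then $\nu_y\to\rho\,du$ vaguely, and $\nu_y([-r,r])\le Cr$ for $r,y\ge1$. So the two integrals in (16) tend to $\pi\rho$ and $0$. The cutoffs $|x_l|<y$ and $|l|\le\rho y$ differ by $o(y)$ terms of size $O(1/y)$. Hence the state is normalised exactly when $a=\lim_n\sum_{|l|\le n}h(x_l)$, and in that case $kb_j$ is the drift in (B).

Conversely, for a normalised state, Vitali's theorem gives $m(yz)\to i\pi\rho$ on the upper half-plane. So $\nu_y\to\rho\,du$, and $x_j/j\to1/\rho$. Thus the normalised states correspond exactly to $\mathcal X_\rho$.

*Edge.* We have $\operatorname{Re}m(iy)=a+\sum_l[x_l/(x_l^2+y^2)-h(x_l)]$. So for a normalised state, $kb_j$ is the drift in (E).

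If $x$ is Airy-bounded, its normalised transform is
$$m(z)=-\frac{\mathrm{Ai}'(z)}{\mathrm{Ai}(z)}+\sum_{j\ge1}\Big[\frac1{x_{-j}-z}-\frac1{\mathfrak a_j-z}\Big].\tag{17}$$
Indeed, on the imaginary axis the first term is $\sqrt z+O(1/|z|)$, and the sum tends to $0$ by dominated convergence. The counting function of $x$ is $\frac2{3\pi}r^{3/2}+O(1+\sqrt r)$. Integration by parts gives
$$\int f_0\,d\nu_y=-\frac{\sqrt y}\pi\int_0^\infty f_0(u)\sqrt u\,du+o(1)=\sqrt{y/2}-\frac{2\sqrt y}\pi+o(1).$$
By (16), $a=\lim_y[\sum_{|x_l|<y}h(x_l)+2\sqrt y/\pi]$. So the drifts in (E) and (E′) agree at $x$.

In both cases, Harnack's inequality and (11) show that $m'\to0$ near $iy$ as $y\to\infty$. Hence $m(\cdot-u)$ is normalised whenever $m$ is, for real $u$. By (3), the classes $\mathcal X_\rho$ and $\mathcal X_{\rm Ai}$, and the drifts on them, are translation invariant.

**Step 2: existence.** Run the canonical solution from a normalised state. By (15), almost surely, for every $t$,
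$$m_t(z_n)=g(in)+o(1),\qquad z_n=in-kt\,g(in)+o(1).$$
Harnack's inequality and (11) give $|m_t'|\le C|g(in)|/n$ on $|z-in|\le n/2$. Below, $n=\lfloor y\rfloor$.

In the bulk, it follows that $m_t(iy)\to i\pi\rho$. So the state stays normalised, and $X$ solves (B).

At the edge, we first obtain $m_t(iy)=\sqrt{iy}+O(1)$. By Vitali's theorem, $y^{-1/2}m_t(yz)\to\sqrt z$ locally uniformly. Therefore
$$m_t'(z)=\frac{1+o(1)}{2\sqrt{iy}}\qquad\text{for }z=iy+O(\sqrt y).$$
Integrating from $z_n$ to $iy$ gives $m_t(iy)-\sqrt{iy}\to kt/2$. So $m_t-kt/2$ is normalised, and $X_j(t)+k^2t^2/4$ solves (E).

**Step 3: uniqueness.** Suppose the limits in one of (B), (E), (E′) exist at a configuration with distinct particles. Subtracting them for two neighbours shows that $Q<\infty$. Each limit then differs from the series in (D) by a quantity independent of $j$. So every solution of these equations solves (D).

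By Theorem 1, any solution of (B) or (E) is a common translate of the one constructed in Step 2. The two have equal drifts by translation invariance, so they coincide.

**Step 4: the stationary processes.** Let $\lambda^N$ be the stationary $N$-particle solution of
$$d\lambda_j=k^{-1/2}dB_j+\sum_{l\ne j}\frac{ds}{\lambda_j-\lambda_l}-\frac{\lambda_j}2\,ds.$$
Its marginal is the Gaussian $\beta$-ensemble. By definition, $\mathcal A^\beta$ is the limit of $A^N(s)=N^{1/6}\lambda^N(sN^{-1/3})-2N^{2/3}$. We use the following fixed-time results, valid for all $\beta>0$.

* The points $\sqrt N\lambda^N_j(0)$ converge in law to $\mathrm{Sine}_\beta$ with density $1/\pi$ [VV]. Other densities follow by scaling.
* The top points of $A^N(0)$ converge jointly to the Airy$_\beta$ point process [RRV], which is almost surely Airy-bounded [HZ].
* Let $s_N(z)=N^{-1}\sum_j(\lambda^N_j(0)/\sqrt N-z)^{-1}$, and let $m_{\rm sc}$ be the semicircle transform. There is $\eta_0>0$ such that, for $|E|\le2$ and $N^{-1}\le\eta\le\eta_0$,
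$$\mathbb E|s_N(E+i\eta)-m_{\rm sc}(E+i\eta)|^2\le C(N\eta)^{-2}.$$
This follows from [BMP, Theorem 1.1].

The process $\Lambda(t)=\sqrt{1+kt}\,\lambda^N(\log(1+kt))$ solves (1). In the bulk and at the edge respectively, put
$$X^N(t)=\sqrt N\,\Lambda(t/N),\qquad X^N(t)=N^{1/6}\Lambda(tN^{-1/3})-2N^{2/3}-kN^{1/3}t.$$
Label the particles from the origin in the bulk and from the top at the edge. These are canonical solutions, with initial transforms $s_N(z/N)$ and $N^{1/3}(1+s_N(2+zN^{-2/3}))$.

With $\rho=1/\pi$, the local law gives
$$\limsup_N\mathbb E|m^N_0(iy)-g(iy)|^2\le C/y^2\qquad(y\ge1).$$
So $m_0^N(i)$ is tight. Every subsequential limit of the initial states is a state, and satisfies $m(in)-g(in)\to0$ almost surely, by Fatou's lemma and Borel–Cantelli. Harnack's inequality and (11) extend this to real $y$. The limit is therefore the normalised state of $\mathrm{Sine}_\beta$ or Airy$_\beta$.

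By Skorokhod representation and Theorem 2(b), $X^N$ converges in law to the canonical solution $X$ from that state. Locally uniformly in $t$, in the two cases,
$$X^N(t)=(1+o(1))\sqrt N\,\lambda^N\Big(\frac{kt+o(1)}N\Big),\qquad X^N(t)=(1+o(1))A^N(kt+o(1))-\frac{k^2t^2}4+o(1),$$
where the $o(1)$ terms are deterministic. Stationarity and reversibility pass to the limit. At the edge, $X(t)+k^2t^2/4$ has the law of $\mathcal A^\beta(kt)$ as a process. This proves (c).

**Step 5: the sharp cutoff.** For two finite systems (9) with the same noise, the same $v$, and $c=0$, the differences $\xi_j=X_j-\tilde X_j$ satisfy
$$\dot\xi_j=k\sum_{l\ne j}\frac{\xi_l-\xi_j}{(X_j-X_l)(\tilde X_j-\tilde X_l)}.$$
The denominators are positive, so $\max_j|\xi_j|$ is nonincreasing.

By (17), any two normalised Airy-bounded states are limits of their truncations with $c=0$ and the same constants $v_n$. By Theorem 2(b), their solutions stay within the initial supremum distance of each other.

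Take one of the two solutions to be stationary. By Fubini's theorem, the other is almost surely Airy-bounded at almost every time. By Step 1, it solves (E′). Translates of Airy-bounded configurations are Airy-bounded, so uniqueness follows as in Step 3. ∎

## 7. Proof of Theorem 4

**Localisation.** Choose finitely many disjoint finite label intervals $I_\nu$, bounded open intervals $U_\nu$ with rational endpoints, rational times $0<s<s'<T_*$, and a rational $\delta>0$. The associated *window* starts at $s$. It ends at $s'$, or as soon as one of the following conditions fails:

* $X_j\in U_\nu$ for all $j\in I_\nu$;
* $\operatorname{dist}(X_l,U_\nu)>\delta$ for all $l\notin I_\nu$;
* $|\zeta|<1/\delta$.

There are countably many windows. Any time $t_0>0$ at which the $I_\nu$ are clusters lies inside one. The $U_\nu$ can be taken arbitrarily short, and $s$ can be any rational just below $t_0$. By (14), during a window we have $-C\le e_{I_\nu}'\le0$ on $U_\nu$, with $C$ deterministic.

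**(a)** We must exclude one cluster of size at least three, or two clusters of size two. In either case the sizes $n_\nu$ satisfy $\sum_\nu(n_\nu-1)\ge2$.

Let $\sigma_\nu$ be the value of $\sigma$ at the centre of $U_\nu$. Take $U_\nu$ so short that $|\sigma^2/\sigma_\nu^2-1|\le\varepsilon$ on it. With $\bar X_\nu$ the mean of the particles in $I_\nu$, put
$$S=\sum_\nu\sigma_\nu^{-2}\sum_{j\in I_\nu}(X_j-\bar X_\nu)^2.$$
By (13), during the window $S$ has drift
$$\sum_\nu\sigma_\nu^{-2}\Big[\Big(1-\frac1{n_\nu}\Big)\sum_{j\in I_\nu}\sigma^2(X_j)+kn_\nu(n_\nu-1)\Big]+O(S),$$
and $d\langle S\rangle\le4(1+\varepsilon)S\,dt$. While $S>0$, the drift of $\log S$ is therefore at least
$$\frac{2(1-\varepsilon)+2k/\sup\sigma^2-2(1+\varepsilon)}S-C.$$
For small $\varepsilon$, this is at least $-C$.

A continuous local martingale cannot tend to $-\infty$. So on $\{S(s)>0\}$, the process $S$ does not vanish during the window. Integrability of the reciprocal gaps implies that $S>0$ on a dense open set of times. We may therefore choose $s$ with $S(s)>0$, which proves (a).

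**(b)** Use windows for the single pair $I=\{j,j+1\}$. Put $Y=(X_{j+1}-X_j)^2$ and $\Sigma=\sigma^2(X_j)+\sigma^2(X_{j+1})$. In the bi-Lipschitz clock $r=\int\Sigma\,dt$,
$$dY=2\sqrt Y\,d\hat B+\Big(1+\frac{4k}\Sigma+O(Y)\Big)dr,$$
where $\hat B$ is a Brownian motion.

Fix $\varepsilon\in(0,1)$. Take $U$ short, with centre $u$, and also end the window when $Y$ reaches a small rational level. The drift is then within $\varepsilon$ of $d_0=1+2k/\sigma^2(u)$.

Start at the first zero of $Y$ in the window, if there is one. By the comparison theorem [IW, Theorem VI.1.1], $Y$ lies between squared Bessel processes of dimensions $d_0-\varepsilon$ and $d_0+\varepsilon$, started at $0$, until the window ends.

The zero set of a squared Bessel process of dimension $d>0$, started at $0$, almost surely has Hausdorff dimension $(1-d/2)_+$ in every initial interval [LX]. So in every such window that meets $\mathcal Z_j$, the dimension of $\mathcal Z_j$ is within $\varepsilon/2$ of $(1/2-k/\sigma^2(u))_+$.

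Each point of $\mathcal Z_j\cap J$ lies in such a window contained in $J$, with $|U|<\varepsilon$. Countable stability of Hausdorff dimension and $\varepsilon\downarrow0$ give (b).

**(c)** Let $\sigma\equiv1$. For a single pair, the computation in (a) shows that the drift of $\log S$ is at least $(2k-1)/S-C$. This excludes collisions when $\beta\ge1$.

Let $\beta<1$. By (13) and (14), the gap $\Gamma_j=X_{j+1}-X_j$ has drift at most $2k/\Gamma_j$. Let $\hat\Gamma_j\ge0$ solve
$$d\hat\Gamma_j=d(B_{j+1}-B_j)+\frac{2k}{\hat\Gamma_j}\,dt,\qquad\hat\Gamma_j(0)\ge\Gamma_j(0).$$
The difference $\Gamma_j-\hat\Gamma_j$ is absolutely continuous and nonincreasing wherever it is positive. Hence $\Gamma_j\le\hat\Gamma_j$.

The process $\hat\Gamma_j/\sqrt2$ is a Bessel process of dimension $1+\beta<2$. Its zero set is unbounded, so $\mathcal Z_j$ is unbounded when $T_*=\infty$.

Finally, suppose infinitely many initial gaps are at most $L$. Choose infinitely many disjoint pairs among them, and start each $\hat\Gamma_j$ at $L$. These processes are independent and identically distributed. Each vanishes in a given rational time interval with positive probability. So almost surely every such interval in $(0,T_*)$ contains a collision, and (b) gives the dimension. ∎
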